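\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}
\title{The Talbot dichotomy for closed vortex filaments with corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, at every time, the regularity of the binormal flow issued from a closed polygon, or from a piecewise smooth closed curve with corners. No smallness, symmetry or commensurability is assumed. For a curve of length $2\pi$, the tangent is continuous if and only if $t/\pi$ is irrational, and its H\"older exponent is then the reciprocal of the irrationality exponent of $t/\pi$. At almost every time, its component in almost every direction has a graph of box dimension $\frac32$. For the 1D cubic NLS these data are periodic sums of Dirac masses, of critical regularity. The main tool is a nonlinear form of Weyl's inequality for quadratic exponential sums. It also shows that all closed curves of finite total curvature without cusps have a H\"older continuous tangent at almost every time.
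\end{abstract}
\maketitle

\section{Introduction}
We study closed curves in $\R^3$ moving by the binormal flow
\begin{equation}\label{BF}
\chi_t=\chi_x\times\chi_{xx},\qquad \chi|_{t=0}=\chi_0,
\end{equation}
the classical model for a vortex filament. The length is normalized so that the arclength $x$ ranges over $\T=\R/2\pi\Z$, and $T=\chi_x$ is the unit tangent. Hasimoto's transform \cite{Ha} turns \eqref{BF} into
\begin{equation}\label{NLS}
iu_t+u_{xx}+|u|^2u=0.
\end{equation}
A corner of the curve corresponds to a Dirac mass in $u$. Curves with corners therefore sit at the scaling-critical regularity $\mathcal FL^\infty$.

For infinite curves, one corner is resolved by the self-similar solutions of \cite{GRV}, and polygonal lines with decaying angles were evolved in \cite{BV}. Banica, Luc\`a, Tzvetkov and Vega \cite{BLTV} proved that chirped periodic data for \eqref{NLS} give solutions $\sum_jA_j(t)e^{it\Delta}\delta_j$ that blow up by a logarithmic loss of phase. They deduced a criterion for the formation of corners; see also \cite{BLTV2}. In these works the amplitudes are square summable and the corners lie on a lattice. A closed polygon, unrolled on the line, has amplitudes that do not decay, and its corners need not lie on a lattice.

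Jerrard and Smets \cite{JS} constructed generalized solutions for rough closed curves, and saw polygons reappear in simulations. De la Hoz and Vega \cite{HV1} explained this for regular polygons at rational times, using Galilean invariance and assuming uniqueness; see also \cite{CH}, and \cite{HV2} for simulations of irregular polygons. At irrational times they observed a fractal tangent, and left its description as an open question.

The model for this behavior is the Talbot effect for the linear Schr\"odinger equation on $\T$. A solution with step data is continuous at irrational times (Oskolkov \cite{Os}). Its regularity is governed by the continued fraction of the time (Kapitanski and Rodnianski \cite{KR}). Its graph has dimension $\frac32$ at almost every time, as predicted by Berry \cite{Be} and proved by Rodnianski \cite{Ro}. Erdo\u gan and Tzirakis \cite{ET} extended the first and last of these results to \eqref{NLS} with data of bounded variation, and \cite{CET} transferred them to filaments one derivative smoother than a polygon. These extensions show that the nonlinear term is a smoother perturbation. That fails for Dirac masses, and the polygonal case is described in \cite{CET} as apparently out of reach. For the Benjamin--Ono equation see \cite{Ch}.

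Our aim is to prove the full dichotomy for \eqref{BF} with corners. We first say which solution is meant. For $0<\delta<1$, let $\mathcal R_\delta$ be the set of smooth closed curves of length $2\pi$ whose arcs of length $\delta$ have total curvature at most $\pi-\delta$. A \emph{rounding} of $\chi_0$ is a sequence in one of the sets $\mathcal R_\delta$ that converges uniformly to $\chi_0$. Roundings exist when $\chi_0'$ has bounded variation and no antipodal jump, that is, when $\chi_0$ has finite total curvature and no cusp. Indeed, $\chi_0'$ is then locally a single step plus a function of small variation, so it suffices to mollify, rescale and reparametrize.

\begin{proposition}\label{flow}
Let $\chi_0$ be a closed curve of finite total curvature without cusps. There is a continuous map $\chi:\R\times\T\to\R^3$, with each $\chi(t)$ parametrized by arclength, with the following property. For every rounding of $\chi_0$ there is a bounded real sequence $c_l$ such that the corresponding smooth solutions satisfy $\chi^l(t,x+c_lt)\to\chi(t,x)$ locally uniformly. For every $t$ the tangents converge in $L^2(\T)$.
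\end{proposition}

This determines $\chi$ up to a sliding $x\mapsto x+ct$, which affects none of our statements; on the role of sliding see \cite{JS2}. We call $\chi$ the solution with datum $\chi_0$.

The irrationality exponent $\mu(\tau)\in[2,\infty]$ of an irrational $\tau$ is the supremum of the $\mu$ for which $|\tau-p/q|\le q^{-\mu}$ has infinitely many solutions. It equals $2$ for almost every $\tau$. Our main result is the following.

\begin{theorem}\label{main}
Let $\chi_0$ be a closed curve of length $2\pi$ with $n\ge1$ corners, of turning angles $\rho_1,\dots,\rho_n\in(0,\pi)$, and with square integrable curvature between the corners. Let $T$ be the tangent of the solution, $t\in\R$ and $\tau=t/\pi$.
\begin{enumerate}
\item[(i)] $T(t,\cdot)$ is continuous if and only if $\tau$ is irrational.
\item[(ii)] If $\tau$ is irrational, then $T(t,\cdot)\in C^\alpha(\T)$ for all $0<\alpha<1/\mu(\tau)$, and for no $\alpha>1/\mu(\tau)$.
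\item[(iii)] If $\mu(\tau)=2$, then for almost every $e\in\mathbb S^2$ the graph of $x\mapsto T(t,x)\cdot e$ has upper and lower box dimension $\frac32$.
\end{enumerate}
\end{theorem}

\begin{remark}
Taking $t<0$, every closed polygon without cusps is formed in finite time from a closed curve that is $C^{1,\alpha}$ for all $\alpha<\frac12$. This is a counterpart for closed curves of the corner formation in \cite{BLTV}. Here the singular times are dense.
\end{remark}

For polygons we also describe the singular times.

\begin{theorem}\label{rat}
Let $\chi_0$ in Theorem \ref{main} be a polygon, and let $t=\pi p/q$ with $p,q$ coprime. Let $G\subset\T$ be the group generated by $2\pi/q$ and the side lengths. Then $T_x(t,\cdot)$ is a finite, purely atomic measure carried by a coset of $G$. The turning angles $\rho(y)$ at its atoms satisfy
\[
\prod_y\cos\frac{\rho(y)}2=\prod_{j=1}^n\cos\frac{\rho_j}2 .
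\]
\end{theorem}

If the sides are commensurable then $G$ is finite and $\chi(t)$ is a polygon. The identity extends the angle formula found numerically in \cite{HV1,HV2}.

We outline the proof. At a large imaginary spectral parameter $i\eta$, the Floquet solution of the Lax pair points along a nonlinear average of $T$ at scale $1/\eta$. Its derivative in $\eta$ is measured by a scalar $b$, which acts as a wave packet coefficient of $T$. We establish three facts about $b$. It obeys a sharp $L^2_x$ bound, because the spectrum is conserved. It is Galilean covariant. Finally, it depends analytically on the initial data, uniformly in $\eta$. The last fact rests on an a priori bound for a Riemann--Hilbert problem, which we get for large data from unitarity and the two-constants theorem.

We then attach a phase to each corner and expand $b$ in a Fourier series in these phases. Each coefficient is an eigenfunction of the Galilean boosts. If it were large at one point it would be large along a whole orbit, against the $L^2$ bound. This yields Weyl's inequality without summing any exponential series.

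Several ingredients have earlier sources. The reconstruction of the curve is Sym's \cite{Sy}, and the integral equation in Lemma \ref{dep} is that of Beals and Coifman \cite{BC}. A different Riemann--Hilbert problem for the periodic equation \eqref{NLS} is given in \cite{DFL}. Large imaginary spectral parameters are used for rough conservation laws in \cite{KT,KVZ}. Equation \eqref{bike} below is the bicycle equation, whose link with \eqref{BF} is studied in \cite{BLPT}. The use of Galilean symmetry for polygons goes back to \cite{HV1}.

The method also gives a smoothing estimate that involves only the total curvature.

\begin{theorem}\label{BV}
Let $0<\delta<1$, and let $t/\pi$ be irrational with $\mu(t/\pi)<\infty$. There are $\alpha,C>0$, depending only on $\delta$ and $t$, such that all smooth solutions with data in $\mathcal R_\delta$ satisfy
\[
\|T(t,\cdot)\|_{C^\alpha(\T)}\le C.
\]
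Hence every solution in Proposition \ref{flow} has a H\"older continuous tangent at such times.
\end{theorem}

In this generality we do not obtain the sharp exponent, and we do not treat Liouville times.

Section 2 proves Proposition \ref{flow} and Theorem \ref{main}. Sections 3 and 4 prove Theorems \ref{rat} and \ref{BV}.

\section{Proof of Theorem \ref{main}}

\subsection{The equations}
Let $\sigma$ be the triple of Pauli matrices. We identify $v\in\R^3$ with $\frac1{2i}v\cdot\sigma\in\mathfrak{su}(2)$, so that the cross product is the commutator. We write $|v|$ for Euclidean length and $\|\cdot\|$ for the operator norm; note that $\|A^{-1}\|=\|A\|\ge1$ on $SL_2(\C)$. Set
\[
D(z)=\exp(ze_3)=\diag(e^{-iz/2},e^{iz/2}).
\]

Let $u$ be a smooth $2\pi$-periodic solution of \eqref{NLS}, and $Q=\frac1{\sqrt2}\begin{pmatrix}0&-\bar u\\u&0\end{pmatrix}$. Equation \eqref{NLS} is the compatibility condition of
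\begin{equation}\label{lax}
F_x=(ze_3+Q)F,\qquad F_t=\big(-z^2e_3-zQ+2e_3(Q_x-Q^2)\big)F.
\end{equation}
Let $F(t,x,z)$ be the solution with $F(0,0,z)=F_0\in SU(2)$. Fix $a\in[0,2]$, write $z=\lambda+a$ throughout, and put
\[
\Psi(t,x,\lambda)=F(t,x,a)^{-1}F(t,x,z),\qquad M(\lambda)=F_0^{-1}F(0,2\pi,z).
\]
With $X=\partial_\lambda\Psi|_{\lambda=0}$ and $T=X_x$ we have
\begin{equation}\label{psi}
\Psi_x=\lambda T\Psi,\qquad \Psi(t,x+2\pi,\lambda)=M(0)^{-1}\Psi(t,x,\lambda)M(\lambda).
\end{equation}
From \eqref{lax} at $z=a$ one finds $T=F^{-1}e_3F$, $|T_x|=|Q|$ and $X_t=T\times T_x-2aT$. Thus $X(t,x+2at)$ solves \eqref{BF}.

Up to a translation, every smooth closed solution arises in this way. Take a parallel frame along $\chi_0$ and twist it at a constant rate $a$ so that it closes up. This gives $g:\T\to SU(2)$ with $\chi_0'=g^{-1}e_3g$ and $g_x=(ae_3+Q)g$, where $Q$ is off-diagonal. It defines $u(0)$, and we take $F_0=g(0)$. Then $M(0)=I$, and $M$ is the monodromy of $\Psi_x=\lambda\chi_0'\Psi$.

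The following two notions survive the passage to rough curves. A \emph{datum} with constant $K\ge3$ is a triple $(M,\Phi,\zeta)$ such that:
\begin{itemize}
\item $M:\C\to SL_2(\C)$ is entire and unitary on $\R$, with $\|M(\lambda)\|\le e^{\pi|\Im\lambda|}$;
\item $\Phi$ and $\zeta$ are holomorphic on $\Im\lambda>K-1$, with values in $SL_2(\C)$ and $\C$, and
\[
M=\Phi D(2\pi\zeta)\Phi^{-1},\qquad \|\Phi\|+|\zeta-\lambda|\le K-2 .
\]
\end{itemize}
In particular $\Im\zeta>1$. The constant $K$ may always be increased. A \emph{wave function at $(t,x)$} for this datum is an entire map $\Psi:\C\to SL_2(\C)$, unitary on $\R$, with $\log\|\Psi\|=O(1+|\lambda|^2)$, such that
\begin{equation}\label{Y}
Y=\Psi\,\Phi\,D(t\zeta^2-x\zeta)\quad\text{is bounded on }\Im\lambda\ge K.
\end{equation}

\begin{lemma}\label{smooth}
Let $u$ be smooth and assume that
\begin{equation}\label{loc}
\int_I|Q(0,x)|\,dx\le\pi-\delta\quad\text{for all intervals $I$ of length }\delta.
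\end{equation}
Then $M$ is part of a datum with constant $K(\delta)$, and $\Psi(t,x,\cdot)$ is a wave function at $(t,x)$.
\end{lemma}

\begin{proof}
By conjugation we may take $F_0=I$. The conditions on $M$ and the growth of $\Psi$ follow from \eqref{lax}. Let $\eta=\Im\lambda$, and at $t=0$ let $f$ solve $f_x=(ze_3+Q)f$ with $f(0)=(1,0)$. The angle $\varphi=2\arctan|f_2/f_1|$ is the distance to the north pole in $\C P^1=\mathbb S^2$. Since $Q$ acts by rotations,
\[
\varphi'\le|Q|-\eta\sin\varphi .
\]
Suppose $\varphi(x)>\delta/4$, and let $y<x$ be the last point where $\varphi=\delta/4$. By \eqref{loc}, $\sin\varphi\ge\sin(\delta/4)$ on $[y,\min(x,y+\delta/2)]$. If $\eta\delta\sin(\delta/4)>2\pi$, this forces $x-y\le\delta/2$. Hence for all $x\ge0$
\begin{equation}\label{angle}
\varphi(x)\le\frac\delta4+\int_{x-\delta/2}^x|Q|.
\end{equation}
So $f_2/f_1$ is bounded, and the first equation of the system gives $|f_1(2\pi m)|\ge e^{m(\pi\eta-C)}$. For large $\eta$, $M$ therefore has an eigenvalue of modulus greater than $1$. As $m\to\infty$, the direction of $f(x+2\pi m)$ tends to that of the corresponding Floquet solution. This direction $(1,r_+(x))$ is periodic and also satisfies \eqref{angle}.

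Reversing $x$ and exchanging the components gives the other Floquet direction $(r_-(x),1)$. Its distance to the south pole is at most $\delta/4+\int_x^{x+\delta/2}|Q|$. The two distances add up to at most $\pi-\delta/2$. Thus $|r_\pm|\le C$ and $|r_+r_-|\le1-c$, with constants depending on $\delta$. We obtain a datum by setting
\begin{equation}\label{Phi}
\Phi=\begin{pmatrix}1&r_-\\r_+&1\end{pmatrix}\diag\Big(1,\frac1{1-r_+r_-}\Big)\Big|_{x=0},\qquad
\zeta=z+\frac i\pi\int_0^{2\pi}Q_{12}r_+\,dx .
\end{equation}

It remains to check \eqref{Y} for large $|\lambda|$, and here the constants may depend on $u,t,x$. At each time, the ratio $r=f_2/f_1$ of a solution satisfies $r_x=izr+Q_{21}-Q_{12}r^2$. On periodic functions, $(\partial_x-iz)^{-1}$ has norm at most $1/\eta$ in $L^\infty$. Substituting $r=iQ_{21}/z+\tilde r$, a contraction argument gives a periodic solution $r=O(|z|^{-1})$, locally uniformly in time. Its Floquet multiplier has modulus greater than $1$, so $r$ is the ratio of the first column $f$ of $F\Phi$. Now \eqref{lax} and \eqref{Phi} give
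\[
\partial_x\log f_1=-\tfrac i2z+O(1),\qquad \partial_t\log f_1=\tfrac i2z^2+O(1),\qquad \zeta^2=z^2+O(1).
\]
Hence the first column of $Y$ is bounded. The second column is treated in the same way.
\end{proof}

\subsection{Construction of the solution}
In this subsection and the next, constants depend only on $K$ and on a bound for $|t|$. For $j\in\Z$ let $m_j$ be an integer nearest to $(x-2jt)/2\pi$, and put
\[
\Omega_j=\{|\Re\lambda-j|\le\tfrac12,\ |\Im\lambda|\le K\},\qquad Y_j=\Psi M^{-m_j}.
\]
The next lemma turns the qualitative condition \eqref{Y} into a uniform bound.

\begin{lemma}\label{apriori}
Every wave function satisfies $\|Y\|\le C$ on $\Im\lambda\ge K$, and $\|Y_j\|\le C$ on $\Omega_j$ for all $j$. Two wave functions at $(t,x)$ differ by a constant left factor in $SU(2)$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{jump}
Y_j^{-1}Y_{j+1}=M^{m_j-m_{j+1}},\qquad
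Y_j^{-1}Y=\Phi\,D\big(t(\zeta-j)^2+\gamma_j(\zeta-j)+\gamma_j'\big),
\end{equation}
where $\gamma_j=2\pi m_j+2jt-x\in[-\pi,\pi]$ and $\gamma_j'=tj^2+(2\pi m_j-x)j$ is real. The first matrix is bounded on $|\Im\lambda|\le K$. The second is bounded for $|\Re\lambda-j|\le\frac32$ and $K\le\Im\lambda\le K+1$.

Let $s=\sup_{\Im\lambda\ge K}\log\|Y\|<\infty$ and $s_j=\sup_{\Omega_j}\log\|Y_j\|=O(1+j^2)$. The function $\log\|Y_j\|$ is subharmonic, vanishes on $\R$, and is invariant under $\lambda\mapsto\bar\lambda$. Apply the two-constants theorem in the rectangle $|\Re\lambda-j|\le\frac32$, $0\le\Im\lambda\le K+1$. It gives $\vartheta=\vartheta(K)<1$ such that
\[
s_j\le\vartheta\big(C+\max(s,s_{j-1},s_j,s_{j+1})\big).
\]
After $k$ iterations, $s_j\le C+\max(\vartheta s,\vartheta^k\max_{|i-j|\le k}s_i)$. Letting $k\to\infty$ gives $s_j\le C+\vartheta s$. By \eqref{jump}, $\log\|Y\|\le C+\vartheta s$ on the line $\Im\lambda=K$. By Phragm\'en--Lindel\"of, $s\le C+\vartheta s$. This proves the bounds.

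If $\Psi$ and $\tilde\Psi$ are wave functions, $\Psi\tilde\Psi^{-1}$ is therefore bounded in the upper half-plane. By reflection it is bounded on $\C$, hence constant.
\end{proof}

Call a datum \emph{attainable} if $M$ is a locally uniform limit of matrices $M_l$ coming from smooth solutions that satisfy \eqref{loc} with a fixed $\delta$. We then always take $K\ge K(\delta)$.

\begin{lemma}\label{limit}
An attainable datum has at each $(t,x)$ a unique wave function with $\Psi(t,x,0)=I$. For some bounded integers $k_l$,
\[
\Psi_l(t,x+4k_lt,\lambda)\to\Psi(t,x,\lambda)\quad\text{locally uniformly on }\R^2\times\C.
\]
Moreover \eqref{psi} holds, and for every $t$ we have $|T|=1$ almost everywhere.
\end{lemma}

\begin{proof}
By Montel's theorem, subsequences of $(\Phi_l,\zeta_l)$ converge, and each limit completes $M$ to a datum. Two data with the same $M$ differ by a bounded diagonal right factor in $\Phi$ and an even integer in $\zeta$. The first change does not affect \eqref{Y}. Choose bounded integers $k_l$ with $\tilde\zeta_l=\zeta_l-2k_l\to\zeta$, and note that
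\[
t\zeta_l^2-(x+4k_lt)\zeta_l=t\tilde\zeta_l^2-x\tilde\zeta_l+\text{a real constant}.
\]
Let $(t_l,x_l)\to(t,x)$. By Lemma \ref{apriori}, the functions $\Psi_l(t_l,x_l+4k_lt_l,\cdot)$ are uniformly $O(e^{C|\lambda|^2})$. All their limit points are wave functions at $(t,x)$, equal to $I$ at $0$. Uniqueness gives the convergence.

It follows that $X=\partial_\lambda\Psi|_{\lambda=0}$ is $1$-Lipschitz in $x$, that the tangents converge weakly to $T=X_x$, and that \eqref{psi} holds. For $\eta=\Im\lambda\ge K$ let $Y^1$ be the first column of $Y$, and let
\[
N(t,x,\lambda)=\langle Y^1,\sigma Y^1\rangle/|Y^1|^2\in\mathbb S^2
\]
be its direction. The first column $\psi$ of $\Psi\Phi$ has the same direction. By \eqref{psi}, $\partial_x\log|\psi|^2=\eta\,T\cdot N$ and $|\psi(x+2\pi)|=e^{\pi\Im\zeta}|\psi(x)|$. Therefore
\begin{equation}\label{trace0}
\eta\int_0^{2\pi}T\cdot N\,dx=2\pi\Im\zeta .
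\end{equation}
Since $|T|\le1$, letting $\eta\to\infty$ gives $|T|=1$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flow}]
The tangents of a rounding have uniformly bounded variation, so they converge to $\chi_0'$ in $L^1$. Hence $M_l$ converges to the monodromy $M$ of $\Psi_x=\lambda\chi_0'\Psi$. Complete $M$ to a datum, as in the last proof, and set $\chi=\chi_0(0)+X$. Lemma \ref{limit} applies to every rounding, after increasing $K$ if needed, and gives the convergence with $c_l=4k_l-2a_l$. The tangents converge strongly because their weak limit has unit length.
\end{proof}

\subsection{A nonlinear wave packet coefficient}
From now on $t=\pi\tau$ is fixed and omitted from the notation, and $\eta=\Im\lambda\ge2K$. For an attainable datum put
\[
b(x,\lambda)=\det(Y^1,\partial_\lambda Y^1)=(Y^{-1}\partial_\lambda Y)_{21},\qquad N_\eta(x)=N(x,i\eta).
\]
By \eqref{psi}, $Y(x+2\pi)=M(0)^{-1}Y(x)$. Hence $b$ and $|T-N|$ are $2\pi$-periodic. Identity \eqref{trace0} becomes
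\begin{equation}\label{trace}
\|T-N(\cdot,\lambda)\|_{L^2}^2=4\pi\,\frac{\eta-\Im\zeta}\eta\lesssim\frac1\eta .
\end{equation}
Since $|Y^1|\simeq1$, we have $|\partial_\eta N_\eta|=2|b|/|Y^1|^2\simeq|b|$. Together with \eqref{trace} and \eqref{psi}, this gives, for almost every $x$,
\begin{equation}\label{bike}
|T-N_\eta|\lesssim\int_\eta^\infty|b(x,is)|\,ds,\qquad
\partial_xN_\eta=\eta\big(T-(T\cdot N_\eta)N_\eta\big).
\end{equation}
In particular $|\partial_xN_\eta|\le\eta|T-N_\eta|$. Comparing $T$ with $N_\eta$ on intervals of length $1/\eta$, we get for $0<\alpha<1$
\begin{equation}\label{holder}
\|T\|_{C^\alpha}\lesssim_\alpha1+\sup_{x,\eta}\eta^{1+\alpha}|b(x,i\eta)|.
\end{equation}

Below, $p/q$ always denotes a reduced fraction with $|\tau-p/q|\le q^{-2}$, and
\[
W_q(\eta)=\frac1{\sqrt q}+\frac{\sqrt q}\eta .
\]

\begin{lemma}\label{L2}
For each $\eta$ there is a function $h$ on $\T$, with $\|h\|_{L^\infty}\lesssim1$ and $\|h\|_{L^2}\lesssim\eta^{-1/2}$, such that
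\begin{equation}\label{h}
\eta|b|+\eta^2|\partial_\lambda b|+|\partial_xb|\lesssim h(x)\qquad\text{for }\Im\lambda=\eta,\ |\Re\lambda|\le2\eta.
\end{equation}
Moreover, for all $x$ and $0\le\Re\lambda\le1$,
\begin{equation}\label{mean}
\frac1\eta\sum_{0\le k\le\eta}|\eta\,b(x+2kt,\lambda+k)|^2\lesssim W_q(\eta)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $h(x)^2$ be the mean of $|T(x)-N(x,\cdot)|^2$ over the box $[-3\eta,3\eta]+i[\frac\eta2,\frac{3\eta}2]$. Its $L^2$ bound follows from \eqref{trace}. Fix $x$, and write $Y^1=(f_1,f_2)$ in an orthonormal basis of determinant $1$ in which $T(x)$ becomes $e_3$. Then $f_1,f_2$ are bounded and holomorphic in $\lambda$, and $|f_2|=\frac12|Y^1||T-N|$. Since $\partial_xY^1=(\lambda T+\frac i2\zeta)Y^1$,
\[
b=f_1\partial_\lambda f_2-f_2\partial_\lambda f_1,\qquad \partial_xb=i\zeta b+if_1f_2 .
\]
Cauchy's estimates give \eqref{h}.

Let $I_k=x+2kt+[0,1/\eta]$. By \eqref{h},
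\[
|b(x+2kt,\lambda+k)|\le\int_{I_k}(\eta|b|+|\partial_xb|)(y,\lambda+k)\,dy\lesssim\eta^{-1/2}\|h\|_{L^2(I_k)}.
\]
For $q$ consecutive values of $k$, the points $k\tau$ are, modulo $1$, within $1/q$ of $q$ equally spaced points. So each point of $\T$ lies in $O((1+\eta/q)(1+q/\eta))$ of the intervals $I_k$, $0\le k\le\eta$. As $(1+\eta/q)(1+q/\eta)=\eta W_q(\eta)^2$, summing over $k$ gives \eqref{mean}.
\end{proof}

Next we record the Galilean symmetry. For $k\in\Z$, the \emph{boost} of a datum is
\[
\big((-1)^kM(\cdot+k),\ \Phi(\cdot+k),\ \zeta(\cdot+k)-k\big).
\]
With $\zeta'=\zeta-k$ we have $t\zeta^2-x\zeta=t\zeta'^2-(x-2kt)\zeta'+k^2t-kx$. So $\Psi(t,x,\cdot+k)$ is a wave function for the boost at $(t,x-2kt)$. A constant left factor does not change $b$. Hence the coefficient $b^{(k)}$ of the boost satisfies
\begin{equation}\label{gal}
b(x,\lambda+k)=e^{ikx-ik^2t}\,b^{(k)}(x-2kt,\lambda).
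\end{equation}

Finally we study the dependence on the datum. Let $\Gamma=\bigcup_j\partial\Omega_j$, with its edges oriented periodically. Define $\mathbf Y$ off $\Gamma$ as $Y_j$ in $\Omega_j$, as $Y(\lambda)$ above the strip, and as $(Y(\bar\lambda)^*)^{-1}$ below it. Then $\mathbf Y^{\pm1}$ are bounded, and the boundary values satisfy $\mathbf Y_+=\mathbf Y_-J$. Up to inversion and reflection, the jump $J$ is given by \eqref{jump}. So $J$ is an explicit function of the datum and of $(t,x)$.

\begin{lemma}\label{dep}
Fix $x$ and $\lambda$, and let $\tilde J,\tilde b$ correspond to an attainable datum. For any other attainable datum with the same $K$,
\begin{equation}\label{lip}
|b-\tilde b|(x,\lambda)\lesssim\int_\Gamma\frac{\|J(s)-\tilde J(s)\|}{|s-\lambda|^2}\,|ds|.
\end{equation}
Moreover, on the ball of radius $c$ around $\tilde J$ in $L^\infty(\Gamma;\C^{2\times2})$ there is a holomorphic function, bounded by $C$, whose value at the jump of any such datum is $\eta\,b(x,\lambda)$.
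\end{lemma}

\begin{proof}
The function $Z(s)=Y(\lambda)^{-1}\mathbf Y(s)\tilde{\mathbf Y}(s)^{-1}\tilde Y(\lambda)$ is bounded and holomorphic off $\Gamma$. It satisfies $Z(\lambda)=I$, $Z'(\lambda)_{21}=b-\tilde b$, and
\[
Z_+=Z_-(I+\mathcal E),\qquad \mathcal E=\tilde Y(\lambda)^{-1}\tilde{\mathbf Y}_-(J-\tilde J)\tilde{\mathbf Y}_+^{-1}\tilde Y(\lambda).
\]
Let $V(s)=Z(s)/(s-\lambda)$, and let $\mathcal C$ be the Cauchy integral over $\Gamma$. Apply Cauchy's formula in each component of $\C\setminus\Gamma$ and add the results. The sum converges absolutely and gives
\[
V(s)=\frac I{s-\lambda}+\mathcal C(V_-\mathcal E)(s),\qquad Z'(\lambda)=\mathcal C(V_-\mathcal E)(\lambda).
\]
This proves \eqref{lip}.

The boundary operator $\mathcal C_-$ is bounded on $L^2(\Gamma)$. This is classical on finite unions of segments. Between distant cells $j$ and $k$ the kernel is a constant times $(j-k)^{-1}+O((j-k)^{-2})$, and Hilbert's inequality applies. So for $\|J-\tilde J\|_\infty<c$ the equation
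\[
V_-=(\cdot-\lambda)^{-1}I+\mathcal C_-(V_-\mathcal E)
\]
has a unique solution in $L^2(\Gamma)$. It is given by a Neumann series, hence is holomorphic in $J$. Since $\|(\cdot-\lambda)^{-1}\|_{L^2(\Gamma)}\lesssim\eta^{-1/2}$, the Cauchy--Schwarz inequality bounds $\eta\,\mathcal C(V_-\mathcal E)(\lambda)$ by a constant.
\end{proof}

\subsection{Weyl's inequality for curves with corners}
Let $\chi_0$ be as in Theorem \ref{main}, with corners at $0<x_1<\dots<x_n<2\pi$. Constants may now depend on $\chi_0$. Put
\[
E=-\sum_j\log\cos\frac{\rho_j}2>0,\qquad y_\nu=\sum_j\nu_jx_j\quad(\nu\in\Z^n).
\]

\begin{proposition}\label{weyl}
As $\eta\to\infty$,
\begin{equation}\label{energy}
\|T-N_\eta\|_{L^2}^2=\frac{4E+o(1)}\eta .
\end{equation}
For a suitable datum of $\chi_0$ there are functions $b_\nu(x,\lambda)$, indexed by the $\nu\in\Z^n$ with $\sum\nu_j=1$, periodic in $x$ and holomorphic in $\lambda$, such that
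\begin{gather}
b(x,i\eta)=\sum_\nu b_\nu(x,i\eta)+o(\eta^{-3/2})\quad\text{uniformly in }x,\label{sum}\\
b_\nu(x,\lambda+k)=e^{ik(x-y_\nu)-ik^2t}\,b_\nu(x-2kt,\lambda)\quad\text{for }k\in\Z,\label{cov}\\
\eta\,|b_\nu(x,\lambda)|\lesssim\min\big(e^{-c|\nu|},W_q(\eta)\big).\label{W}
\end{gather}
For $|\Re\lambda|\le2\eta$ they also satisfy
\begin{equation}\label{der}
\|\partial_xb_\nu\|_{L^\infty}\lesssim1,\qquad \|\partial_xb_\nu\|_{L^2}+\eta^2\|\partial_\lambda b_\nu\|_{L^2}\lesssim\eta^{-1/2}.
\end{equation}
If $\chi_0$ is a polygon, there is no remainder in \eqref{sum}.
\end{proposition}

\begin{proof}
\emph{Step 1: the datum.} Construct $g$ as in \S2.1, transporting the frame across each corner by the rotation about the axis orthogonal to the two tangents. After a rotation of the curve, $g(0)=I$. Then $M$ is the monodromy of the following system. On the arcs, $F_x=(ze_3+Q)F$ with $Q\in L^2$. At $x_j$, $F$ is multiplied on the left by a matrix $R_j\in SU(2)$ with diagonal entries $\cos(\rho_j/2)$.

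We remove $Q$ and attach a phase $\theta_j$ to each corner:
\[
M^\theta(\lambda)=D(2\pi z)\,R_n(\theta_n-zx_n)\cdots R_1(\theta_1-zx_1),\qquad R_j(s)=D(s)R_jD(-s).
\]
Thus $M=M^0$ for a polygon.

Let $F$ be the transfer matrix along an arc starting at $y$, and let $P=e^{iz(x-y)/2}F$. Then $\|P\|\le1$, and its rows satisfy $P_1'=Q_{12}P_2$ and $P_2'=izP_2+Q_{21}P_1$. So $|P_2|\le e^{-\eta(x-y)}+C\eta^{-1/2}$ and $P_1=(1,0)+O(\eta^{-1/2})$. Consequently $e^{i\pi z}M$ and $e^{i\pi z}M^\theta$ tend to $\diag(e^{-E},0)$ as $\eta\to\infty$. The convergence is uniform in $\Re\lambda$ and in $\theta\in\C^n$ with $|\Im\theta|\le1$.

For $K$ large we can therefore define $\Phi$ and $\zeta-z$ as fixed holomorphic functions of the matrix $e^{i\pi z}M$ near $\diag(e^{-E},0)$. Namely, $\Phi$ is normalized as in \eqref{Phi}, and $-i\pi(\zeta-z)$ is the principal logarithm of the large eigenvalue. We do the same for $M^\theta$. Then $\eta-\Im\zeta\to E/\pi$, and \eqref{trace} gives \eqref{energy}.

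For real $\theta$ the datum of $M^\theta$ is attainable, with $\delta$ independent of $\theta$. To see this, write $R_j(\theta_j)=e^{Q_j}$ with $Q_j$ off-diagonal and $|Q_j|=\rho_j$, and mollify $\sum_jQ_j\delta_{x_j}$. Let $J^\theta$ and $b^\theta$ be its jump and its coefficient.

\emph{Step 2: the arcs.} For real $z$, on an arc $[y,y']$, put $S(x)=D(-zx)F(x)D(zy)$, $\tilde Q=D(-zx)QD(zx)$ and $A(x)=\int_y^x\tilde Q$. Then $S$ is unitary and $S'=\tilde QS$. Integrating by parts,
\[
S(y')-I=A(y')S(y')-\int_y^{y'}A\tilde QS\,dx .
\]
By Plancherel's theorem, $A(x)$ is bounded in $L^2(dz)$ uniformly in $x$. Hence $M-M^0\in L^2(\R)$. This function has exponential type, so it belongs to $L^2(\Gamma)$ by the Plancherel--P\'olya inequalities. By \eqref{jump} and Step 1, $\|J-J^0\|\lesssim\|M-M^0\|$ on $\Gamma$, uniformly in $x$. In \eqref{lip} we split $\Gamma$ into a bounded part and a part where this $L^2$ norm is small. We get $b-b^0=o(\eta^{-3/2})$ at $\lambda=i\eta$.

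\emph{Step 3: the phases.} By \eqref{jump} and Step 1, $J^\theta$ is holomorphic and bounded in $L^\infty(\Gamma)$ for $|\Im\theta|<1$. On the lower line we use here the reflection of $J^{\bar\theta}$. By Lemma \ref{dep}, $\theta\mapsto\eta b^\theta(x,\lambda)$ extends to a bounded holomorphic function on a tube around $\T^n$. The width and the bound do not depend on $x$ or $\lambda$. Therefore
\[
b^\theta=\sum_\nu b_\nu e^{i\nu\cdot\theta},\qquad \eta|b_\nu|\lesssim e^{-c|\nu|}.
\]
With Step 2 this proves \eqref{sum}. Averaging the bounds given by \eqref{h} over $\theta$ yields \eqref{der}.

Adding the same real $s$ to all the $\theta_j$ conjugates the datum by $D(s)$, and multiplies $b^\theta$ by $e^{is}$. So $b_\nu=0$ unless $\sum\nu_j=1$. The boost of the datum of $M^\theta$ is the datum with phases $\theta_j-kx_j$. Hence \eqref{gal} gives \eqref{cov}.

Finally, \eqref{mean} holds for every real $\theta$. By Minkowski's inequality it holds for $b_\nu$. By \eqref{cov}, all terms of that sum are now equal. So $\eta|b_\nu|\lesssim W_q(\eta)$ when $0\le\Re\lambda\le1$, and \eqref{cov} removes this restriction.
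\end{proof}

\begin{remark}
If $\beta_\nu(\lambda)$ is the mean of $b_\nu$ over $\T$, then \eqref{cov} says that
\[
b_\nu(x,\lambda)=\sum_k\beta_\nu(\lambda-k)\,e^{ik(x-y_\nu)-ik^2t}.
\]
This is a Fourier multiplier applied to the periodic solution $e^{it\Delta}\delta_{y_\nu}$. In this sense \eqref{sum} is the analogue, for closed curves, of the ansatz used in \cite{BV,BLTV}.
\end{remark}

We shall use \eqref{cov} with $k=q$. Put
\[
w_\nu=\min(e^{-c|\nu|},q^{-1/2}),\qquad d_\nu(x)=\operatorname{dist}\big(x,\ y_\nu+qt+\tfrac{2\pi}q\Z\big).
\]
With $\phi=q(x-y_\nu-qt)$ we have
\begin{equation}\label{covq}
b_\nu(x,\lambda+q)=e^{i\phi}\,b_\nu\big(x-2\pi(q\tau-p),\lambda\big),\qquad |e^{i\phi}-1|\simeq q\,d_\nu(x).
\end{equation}
By \eqref{W} and Cauchy's estimates,
\begin{equation}\label{cauchy}
|\partial_\lambda^mb_\nu|\lesssim w_\nu\,\eta^{-1-m}\qquad\text{for }\eta\ge\max(q,4K),\ m\le2.
\end{equation}
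Also, \eqref{energy} and the triangle inequality give, for large $\eta$,
\begin{equation}\label{lower}
\|N_\eta-N_{2\eta}\|_{L^2}\gtrsim\eta^{-1/2}.
\end{equation}

\subsection{Regularity at irrational times}
Let $\tau$ be irrational. Let $p/q$ and $p'/q'$ be consecutive convergents with $4K\le q<q'$, so that $|q\tau-p|\le1/q'$. Integrating \eqref{W} over $[q,q']$ would lose a factor $\log q'$, which is too much for some Liouville numbers. The next lemma removes it.

\begin{lemma}\label{scales}
We have $\int_q^{q'}|b_\nu(x,i\eta)|\,d\eta\lesssim w_\nu\log(2/w_\nu)$.
\end{lemma}

\begin{proof}
Write $w=w_\nu$, $d=d_\nu(x)$, $f(\eta)=b_\nu(x,i\eta)$ and $H=(wqq')^{1/2}$. On $[q,q']$, \eqref{W} for both convergents gives $\eta|f|\lesssim\min(w,\sqrt{q'}/\eta)$. Since $\sqrt{q'}/(wH)\le w^{-3/2}$, the range $\eta\ge\max(q,H)$ contributes $O(w\log(2/w))$.

It remains to treat $[q,H]$ when $H>q$. Expand the left side of \eqref{covq} by Taylor's formula, and use \eqref{der} and \eqref{cauchy}. At $\lambda=i\eta$ we find
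\begin{equation}\label{ode}
\Big|\partial_\lambda b_\nu-\frac{e^{i\phi}-1}q\,b_\nu\Big|\lesssim\frac1{qq'}+\frac{qw}{\eta^3}.
\end{equation}
Let $H_1$ be the point of $[q,H]$ nearest to $1/d$, with $H_1=H$ if $d=0$.

If $H_1<H$ then $1/d\le H_1$. By \eqref{ode} and \eqref{cauchy}, $|f|\lesssim H_1(w\eta^{-2}+1/(qq'))$. Hence $\int_{H_1}^H|f|\lesssim w$.

If $H_1>q$ then $d\le1/H_1$. By \eqref{ode}, $|f'|\lesssim w/(H_1\eta)+1/(qq')+qw\eta^{-3}$. Hence
\[
\int_q^{H_1}|f|\le H_1|f(H_1)|+\int_q^{H_1}\eta|f'|\,d\eta\lesssim w.\qedhere
\]
\end{proof}

We have $\sum_\nu w_\nu\log(2/w_\nu)\lesssim\sum_\nu w_\nu^{3/4}\lesssim q^{-1/4}$, and the denominators of the convergents grow geometrically. By \eqref{sum} and \eqref{bike}, $N_\eta$ converges uniformly to $T$. So $T$ is continuous at every irrational time.

Now let $\mu(\tau)<\mu<\infty$. Then $q'\lesssim q^{\mu-1}$, and for $q\le\eta\le q'$
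\begin{equation}\label{dioph}
\min(W_q,W_{q'})\lesssim\min\big(q^{-\frac12},\ q^{\frac{\mu-1}2}\eta^{-1}\big)\le\eta^{-1/\mu}.
\end{equation}
By \eqref{sum} and \eqref{W}, $\eta|b(x,i\eta)|\lesssim\eta^{-\alpha}$ for every $\alpha<1/\mu$. With \eqref{holder}, this proves the positive statement in (ii).

\subsection{Lower bounds}
Let $k_\eta(s)=\eta e^{-\eta s}\mathbf 1_{s>0}$. The second equation in \eqref{bike} integrates to
\begin{equation}\label{conv}
N_\eta=k_\eta*\big(T+\tfrac12|T-N_\eta|^2N_\eta\big).
\end{equation}

\begin{lemma}\label{track}
If $T$ is continuous, then $\|T-N_\eta\|_{L^\infty}\le2\|T-k_\eta*T\|_{L^\infty}$ for large $\eta$.
\end{lemma}

\begin{proof}
Let $\omega=\|T-k_\eta*T\|_{L^\infty}$, which is less than $\frac12$ for large $\eta$. Put $f=|T-N_\eta|$ and $v=k_\eta*f^2$. Then $f\le\omega+v/2$ by \eqref{conv}, and $v'=\eta(f^2-v)$. So $v'<0$ wherever $v=1$. As $v$ is periodic with mean $O(1/\eta)$, it follows that $v<1$ everywhere. Thus $f<1$, and $\|f\|_\infty\le\omega+\frac12\|f\|_\infty$.
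\end{proof}

\emph{Rational times.} Let $\tau=p/q$. By \eqref{covq}, $(e^{i\phi}-1)^2b_\nu$ is a second difference of $b_\nu$ in $\lambda$, with step $q$. So \eqref{cauchy} gives, for large $\eta$,
\begin{equation}\label{spike}
\eta|b_\nu(x,i\eta)|\lesssim w_\nu\,(1+\eta d_\nu(x))^{-2}.
\end{equation}
With \eqref{sum}, $|N_\eta-N_{2\eta}|$ is at most a function of integral $O(1/\eta)$ plus $o(\eta^{-1/2})$. Using also \eqref{trace},
\[
\eta\|N_\eta-N_{2\eta}\|_{L^2}^2\lesssim\|N_\eta-N_{2\eta}\|_{L^\infty}+o(1).
\]
If $T$ were continuous, the right side would tend to $0$ by Lemma \ref{track}. This contradicts \eqref{lower}, and completes the proof of (i).

\emph{Sharpness of the exponent.} Let $\tau$ be irrational and $T\in C^\alpha$. Let $\mu\ge2$ be such that $|\tau-p/q|\le q^{-\mu}$ for infinitely many $q$, and for these put $\eta=q^{\mu/2}\ge q$. By \eqref{covq} and \eqref{der}, for $s\in[\eta,2\eta]$,
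\[
\|d_\nu\,b_\nu(\cdot,is)\|_{L^2}\lesssim\eta^{-5/2}+|\tau-p/q|\,\eta^{-1/2}\lesssim\eta^{-5/2}.
\]
Fix $\varepsilon>0$, and let $A$ be the set where $d_\nu\le\eta^{-1+\varepsilon}$ for some $|\nu|\le\log^2\eta$. Then $|A|\lesssim q\eta^{-1+2\varepsilon}$. We use the last estimate for these $\nu$, and the exponential bound in \eqref{W} for the others. This gives
\[
\|N_\eta-N_{2\eta}\|_{L^2(\T\setminus A)}=o(\eta^{-1/2}).
\]
So \eqref{lower} and Lemma \ref{track} yield
\[
\eta^{-1/2}\lesssim\|N_\eta-N_{2\eta}\|_{L^2(A)}\lesssim\eta^{-\alpha}|A|^{1/2}\lesssim\eta^{-\alpha+\frac1\mu-\frac12+\varepsilon}.
\]
Hence $\alpha\le1/\mu$. This completes the proof of (ii).

\emph{Dimension.} Let $\mu(\tau)=2$. The graph of a real $C^\alpha$ function has upper box dimension at most $2-\alpha$, so (ii) gives the upper bound.

For every $\varepsilon>0$ we have shown that $\|T-N_\eta\|_{L^\infty}\lesssim\eta^{-1/2+\varepsilon}$. With \eqref{energy} this gives $\|T-N_\eta\|_{L^1}\gtrsim\eta^{-1/2-\varepsilon}$. By \eqref{conv}, for small $\varepsilon$ the same lower bound holds for $T-k_\eta*T$.

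Consider the seminorm $P_\eta(e)=\|(T-k_\eta*T)\cdot e\|_{L^1}$ on $\R^3$. By Hahn--Banach, $P_\eta(e)\ge|v_\eta\cdot e|$ for some vector with $|v_\eta|\gtrsim\eta^{-1/2-\varepsilon}$. So the set of $e\in\mathbb S^2$ with $P_\eta(e)<\eta^{-1/2-2\varepsilon}$ has measure $O(\eta^{-\varepsilon})$. By Borel--Cantelli, almost every $e$ satisfies $P_\eta(e)\ge\eta^{-1/2-2\varepsilon}$ for all large dyadic $\eta$.

Let $\mathcal N$ be the number of squares of a grid of mesh $1/\eta$ that meet the graph of $f=T\cdot e$. Summing the oscillations of $f$ over the intervals of the grid gives
\[
\|f-f(\cdot-s)\|_{L^1}\lesssim(1+\eta s)\,\eta^{-2}\mathcal N\qquad(s>0).
\]
Therefore $\mathcal N\gtrsim\eta^2P_\eta(e)\ge\eta^{3/2-2\varepsilon}$. Letting $\varepsilon\to0$ along a sequence proves (iii), and Theorem \ref{main} follows.\qed

\section{Proof of Theorem \ref{rat}}
For a polygon there is no remainder in \eqref{sum}. By \eqref{bike} and \eqref{spike}, for large $\eta$,
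\begin{equation}\label{dom}
|\partial_xN_\eta|\le\eta|T-N_\eta|\lesssim\sum_\nu w_\nu\,\eta\,\kappa(\eta d_\nu),\qquad
\kappa(s)=\int_s^\infty\frac{dr}{r(1+r)^2}.
\end{equation}
Here $\kappa$ is integrable on $(0,\infty)$ and $\sum w_\nu<\infty$. So the right side of \eqref{dom} converges weakly to a finite atomic measure carried by
\[
\Lambda=\bigcup_\nu\big(y_\nu+\pi p+\tfrac{2\pi}q\Z\big).
\]
Since $N_\eta\to T$ in $L^2$, a multiple of this measure dominates $|T_x|$. As $\sum\nu_j=1$, we have $\Lambda\subset x_1+\pi p+G$. This proves the first assertion.

Let $y\in\Lambda$, and let $T^\pm$ be the one-sided limits of $T$ at $y$. By \eqref{bike}, subsequences of $s\mapsto N_\eta(y+s/\eta)$ converge locally uniformly to solutions $v:\R\to\mathbb S^2$ of
\[
v'=T^\pm-(T^\pm\cdot v)v\qquad\text{on }\pm s>0.
\]
By \eqref{dom} and Fatou's lemma, $|v-T^\pm|$ is integrable on $\pm s>0$. The angle $\varphi$ between $v$ and $T^\pm$ solves $\varphi'=-\sin\varphi$. Integrability thus forces $v=T^-$ for $s\le0$, and $\varphi(0^+)=\rho(y)<\pi$. In particular $v$ is unique, and
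\[
\int_0^\infty|v-T^+|^2\,ds=\int_0^{\rho(y)}\frac{2(1-\cos\varphi)}{\sin\varphi}\,d\varphi=-4\log\cos\frac{\rho(y)}2 .
\]

Let $\varepsilon>0$. By \eqref{dom}, there are $L$ and finitely many $y\in\Lambda$ such that, for all large $\eta$, the integral of $\eta|T-N_\eta|^2$ outside the intervals $|x-y|\le L/\eta$ is at most $\varepsilon$. Therefore
\[
\lim_{\eta\to\infty}\eta\|T-N_\eta\|_{L^2}^2=-4\sum_{y\in\Lambda}\log\cos\frac{\rho(y)}2 .
\]
By \eqref{energy} this limit is $4E$, which is the claimed identity.\qed

\section{Proof of Theorem \ref{BV}}
We replace the Fourier expansion in the phases by a Taylor expansion in the potential. Constants depend only on $\delta$ and $t$.

Let $Q_*$ and $a$ correspond to a curve of $\mathcal R_\delta$, rotated so that $F_0=I$. We keep $a$ fixed. Let $\mathcal L$ be the complex Banach space of off-diagonal matrices with entries in $L^1(\T)$, and call $Q\in\mathcal L$ real if $Q^*=-Q$. The smooth real $Q$ that satisfy \eqref{loc} form a bounded convex set $\mathcal S$, containing $0$ and $Q_*$. For $Q\in\mathcal S$, let $b[Q]$ be the coefficient of the datum \eqref{Phi}. We claim that for some $\gamma>0$
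\begin{equation}\label{claim}
\eta\,|b[Q_*](x,i\eta)|\lesssim W^\gamma,\qquad W=\min(1,W_q(\eta)).
\end{equation}

The matrix $M$ is an entire function of $Q\in\mathcal L$. It is bounded on bounded sets, uniformly in $\lambda\in\Gamma$. For $Q\in\mathcal S$ and $\Im\lambda=K$, its eigenvalues are uniformly separated, and $r_\pm$ and $(1-r_+r_-)^{-1}$ are bounded. So $\Phi$ and $\zeta$ extend to bounded holomorphic functions on a ball of fixed radius around each point of $\mathcal S$. By continuity and convexity, the extensions agree with \eqref{Phi} on $\mathcal S$. The same then holds for $J$, using on the lower line the reflection of the jump of $-Q^*$. By Lemma \ref{dep}, $\eta b[Q](x,\lambda)$ extends to a holomorphic function bounded by $C$ on a ball of radius $c$ around each point of $\mathcal S$.

Near $Q=0$ consider the vector
\[
\mathbf b(Q)=\big(\eta\,b[Q](x+2kt,i\eta+k)\big)_{0\le k\le\eta},
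\]
measured in the mean square norm. It is $O(1)$ on the complex ball. By \eqref{mean} and density, it is $O(W)$ for small real $Q$. For real $Q$ of small fixed norm, apply the two-constants theorem to $s\mapsto\mathbf b(sQ)$ in the two halves of the unit disc. This gives $|\mathbf b(sQ)|\lesssim W^{1/2}$ for $|s|\le\frac14$.

Write $\mathbf b(Q)=\sum_m\mathbf B_m(Q,\dots,Q)$, with $\mathbf B_m$ symmetric and $m$-linear. Cauchy's estimates, polarization and complexification show that $\mathbf B_m$ has norm at most $C^{m+1}W^{1/2}$ on $\mathcal L$. A bounded multilinear map on $L^1$ with values in a finite-dimensional space has an $L^\infty$ kernel with the same bound.

The $k$th boost of the datum of $Q$ is the datum of $D(-kx)QD(kx)$. This operation multiplies the entries of $Q$ by unimodular functions. By \eqref{gal}, all components of the kernel of $\mathbf B_m$ therefore have the same modulus almost everywhere. So each of them is bounded by $C^{m+1}W^{1/2}$. Summing the series for the component $k=0$, we find $s_0>0$ such that
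\[
\eta\,|b[sQ_*](x,i\eta)|\lesssim W^{1/2}\qquad\text{for }s\in\C,\ |s|\le s_0.
\]
The function $s\mapsto\eta b[sQ_*](x,i\eta)$ is holomorphic and bounded on a fixed complex neighborhood of $[0,1]$. The two-constants theorem in this neighborhood gives \eqref{claim}.

Choose $\mu>\mu(\tau)$. By \eqref{dioph}, \eqref{claim} and \eqref{holder}, $\|T\|_{C^\alpha}\le C$ with $\alpha=\gamma/\mu$. This bound passes to the limit along a rounding, which proves the last assertion.\qed

\end{document}
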